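\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cl}[1]{\mathsf{#1}}

\title{Random 2-SAT is complete for logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding whether a 2-CNF formula is satisfiable is $\cl{NL}$-complete in the worst case. For a random formula with $n$ variables and $m$ clauses, the answer can be guessed from $m$ unless $m=n+O(n^{2/3})$. Inside this scaling window the complexity of the problem has been open. Savitch's algorithm solves it in space $O(\log^2 n)$, and Gamarnik, Mossel and Zadik showed that small $\cl{AC}^0$ circuits do not solve it.

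We show that the average-case complexity is that of deterministic logarithmic space. First, we give a deterministic algorithm that uses space $O(\log n)$ and is correct with high probability at every density. Second, we give a worst-case to average-case reduction. At every point of the window, a function that decides random formulas with small constant error computes all polynomial-size branching programs, through projections and one majority gate. Hence random 2-SAT is not in $\cl{NC}^1$ unless all of logarithmic space is. Unconditionally, it needs $\cl{AC}^0[p]$ circuits of size $\exp(n^{\Omega(1)})$.
\end{abstract}

\section{Introduction}

\paragraph{Background.}
Experiments have long suggested that random satisfiability problems are hardest at the density where they pass from satisfiable to unsatisfiable~\cite{CKT,MSL}. The most convincing explanation would be a reduction from a worst-case problem to random formulas at that density. For clauses of length three or more, there are serious obstacles to such a reduction from an $\cl{NP}$-complete problem~\cite{BT}.

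We consider clauses of length two. This case takes linear time~\cite{APT}, so the relevant resources are memory and circuit depth. In the worst case, 2-SAT is complete for the class $\cl{NL}$ of nondeterministic logarithmic space~\cite{JLL}. It therefore lies in deterministic logarithmic space, $\cl L$, only if $\cl L=\cl{NL}$.

\paragraph{The scaling window.}
A random 2-CNF formula with $cn$ clauses is satisfiable with high probability if $c<1$, and unsatisfiable with high probability if $c>1$~\cite{CR,Go}. Bollob\'as, Borgs, Chayes, Kim and Wilson~\cite{BBCKW} showed that the transition takes place in the window $m=n+O(n^{2/3})$. Outside the window it is enough to count clauses. Inside it, both answers have constant probability, and the answer depends on chains of implications of polynomial length.

\paragraph{Complexity at the threshold.}
Savitch's theorem~\cite{Sa} gives space $O(\log^2 n)$ for all formulas. Even for reachability in digraphs with unique paths, the standard improvement is only a factor $\log\log n$~\cite{AL}. In the other direction, the closest earlier work is that of Gamarnik, Mossel and Zadik~\cite{GMZ}. They deduced from the sharpness of the threshold that depth-$d$ circuits of AND, OR and NOT gates need size $\exp(n^{\Omega(1/d)})$ to decide random 2-SAT. Sharpness alone cannot exclude circuits with majority gates, since majority itself has a sharp threshold.

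These results leave two questions open.
\begin{itemize}
\item Can critical random formulas be decided in logarithmic space?
\item Is deciding them as hard as the worst case of a natural complexity class?
\end{itemize}

\paragraph{Our contributions.}
We answer both questions positively, with matching bounds.
\begin{itemize}
\item Random 2-SAT can be decided in deterministic logarithmic space at every density. The algorithm prunes the formula in rounds. Each round costs only $O(1)$ bits of memory, and $O(\log n)$ rounds suffice for a random formula.
\item Everywhere in the window, deciding random 2-SAT with small constant error is hard for $\cl L$ under nonuniform reductions. We write a branching program into the long chains of a random formula, and this increases the probability of any formula by at most a constant factor. As a consequence, the lower bound of~\cite{GMZ} extends to circuits with modular gates.
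\end{itemize}
To our knowledge, neither result was known before.

Several ingredients are borrowed. The pruning is a form of the tree contraction of Miller and Reif~\cite{MR}. Spending a constant number of bits on each of $O(\log n)$ levels of recursion follows Reingold~\cite{Re}. To follow the degrees we use the cut-off line of Kim~\cite{Ki}, who studied the core of a random 2-CNF formula in detail. Lemma~\ref{lem:unsat} is a robust version of a special case of a theorem of Cooper, Frieze and Sorkin~\cite{CFS}. Lemma~\ref{lem:perm} combines ideas of Cook and McKenzie~\cite{CM} and Barrington~\cite{Ba}. We prove all of these steps in the form that we need.

\paragraph{Organization.}
Section~\ref{sec:def} contains the definitions and the main statements. Section~\ref{sec:upper} gives the algorithm, and Section~\ref{sec:lower} gives the reduction.

\section{Definitions and Results}\label{sec:def}

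\subsection{Basic Definitions}

The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. ``With high probability'' (w.h.p.) means with probability $1-o(1)$ as $n\to\infty$, uniformly in $m$.

\paragraph{Random formulas.}
A \emph{proper clause} is a disjunction of two literals on distinct variables. A formula is \emph{simple} if its clauses are proper and distinct.

\begin{definition}[Random 2-SAT]
$\F(n,m)$ is a uniformly random simple formula with $m$ clauses on $n$ variables. It is presented as a vector of $4\binom n2$ bits, one for each proper clause.
\end{definition}

We use two known facts. The first is that $\F(n,m)$ is w.h.p.\ satisfiable for $m<n/2$ and w.h.p.\ unsatisfiable for $m>2n$~\cite{CR,Go}. The second is part of the main theorem of~\cite{BBCKW}: for every sufficiently large fixed $\Lambda$ and all large $n$,
\begin{equation}\label{eq:window}
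c\Lambda^{-3}\le \prob\big[\F(n,\lfloor n-\Lambda n^{2/3}\rfloor)\text{ is unsatisfiable}\big]\le C\Lambda^{-3}.
\end{equation}
The probability of unsatisfiability is nondecreasing in $m$.

An occurrence of a literal in a formula is called a \emph{stub}. The two stubs of a clause are \emph{partners}.

\begin{definition}[Pairing Model]
Give each of $2m$ stubs an independent uniform literal. Then form clauses by a uniform perfect matching of the stubs.
\end{definition}

Conditioned on being simple, this formula has the law of $\F(n,m)$. Its clauses are independent, so for $m\le 2n$ it is simple with probability at least $c$. Hence events that hold w.h.p.\ in the pairing model also hold w.h.p.\ for $\F(n,m)$.

\paragraph{Chains, cores and kernels.}
Given a set of stubs, a variable has \emph{type} $(d^+,d^-)$ if it has $d^+$ positive and $d^-$ negative stubs in the set. Its \emph{degree} is $d^++d^-$. The variable is
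\begin{itemize}
\item \emph{pure} if exactly one of $d^+,d^-$ is zero;
\item a \emph{link} if $d^+=d^-=1$;
\item \emph{branching} if $d^+,d^-\ge1$ and $d^++d^-\ge3$.
\end{itemize}
Every branching variable has a stub whose opposite literal has at least two stubs. We call such a stub \emph{fertile}. The stubs of pure and branching variables are \emph{terminal}.

\begin{definition}[Chains and Contraction]
Start at a terminal stub of a formula $G$ and move to its partner. As long as the current stub belongs to a link, move to the other stub of that link and then to its partner. This walk ends at another terminal stub, and the clauses that it traverses form a \emph{chain}. The \emph{contraction} $G^*$ has one clause for each chain, made of the two end stubs.
\end{definition}

A chain with end literals $a,b$ is a path of implications $\neg a\to z_1\to\dots\to z_r\to b$ whose inner variables occur nowhere else in $G$. It can be satisfied exactly when $a\vee b$ holds. The clauses outside all chains form cycles of implications through links, and these can always be satisfied. So $G$ is satisfiable if and only if $G^*$ is. If the stubs of $G$ are uniformly paired then, by symmetry, so are those of $G^*$.

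\begin{definition}[Core and Kernel]
The \emph{core} of a formula is its largest subformula without pure variables. It is reached by repeatedly deleting clauses that contain a pure variable. The \emph{kernel} is the contraction of the core.
\end{definition}

A formula is satisfiable if and only if its kernel is. Every clause outside the core contains a variable that does not occur in the core.

\paragraph{Models of computation.}
A \emph{branching program} is an acyclic digraph with a start node, an accepting sink and a rejecting sink. Each node other than a sink reads one input bit, which selects one of its two outgoing edges. The \emph{size} is the number of nodes. Programs of polynomial size compute the class $\cl{L}/\mathrm{poly}\supseteq\cl L$.

A \emph{projection} is a map of bit strings $w\mapsto\pi(w)$ in which each output coordinate is $0$, $1$, $w_i$ or $1-w_i$ for some $i$. All circuit classes are nonuniform, and $\cl{TC}^0\subseteq\cl{NC}^1\subseteq\cl L/\mathrm{poly}$.

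\subsection{Our Results}

\paragraph{Positive result.}
Our first result is that logarithmic space suffices at every density.

\begin{theorem}[Random 2-SAT in Logarithmic Space]\label{thm:upper}
There is a deterministic algorithm that uses space $O(\log n)$ and w.h.p.\ decides correctly whether $\F(n,m)$ is satisfiable, uniformly over all $m$.
\end{theorem}

\paragraph{Negative result.}
Our second result is that the full power of logarithmic space is needed throughout the window.

\begin{theorem}[Hardness in the Window]\label{thm:lower}
For every $\Lambda>0$ there is $\delta>0$ such that the following holds for all large $n$ and all $m$ with $|m-n|\le\Lambda n^{2/3}$. Let $f$ be a Boolean function that agrees with satisfiability on $\F(n,m)$ with probability at least $1-\delta$.
\begin{enumerate}
\item[(i)] Every branching program of size $s\le n^{1/13}$ is computed, on all inputs, by a majority of $O(s)$ functions $f\circ\pi$, where each $\pi$ is a projection.
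\item[(ii)] For every prime $p$, a depth-$d$ circuit for $f$ with \textup{AND}, \textup{OR}, \textup{NOT} and $\mathrm{MOD}_p$ gates has size at least $\exp(c_p\,n^{1/(54d)})$, where $c_p>0$ depends only on $p$.
\end{enumerate}
\end{theorem}

By Theorems~\ref{thm:upper} and~\ref{thm:lower}, $\cl{NC}^1$ circuits can decide $\F(n,n)$ w.h.p.\ \emph{if and only if} $\cl L\subseteq\cl{NC}^1$. The same equivalence holds for $\cl{TC}^0$.

\begin{remark}[Scope]
Both theorems extend to the model in which clauses are present independently, by conditioning on their number. The algorithm errs on a vanishing fraction of formulas. The constant $\delta$ is small, and we do not show that every constant advantage over guessing is hard to obtain.
\end{remark}

\section{Upper Bound at Every Density}\label{sec:upper}

Unless stated otherwise, probabilities in this section refer to the pairing model with $n/2\le m\le 2n$.

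\subsection{The Random Core}

\paragraph{Degrees.}
To a set of stubs we attach three numbers:
\begin{itemize}
\item $N$, the number of branching variables;
\item $X$, the sum of $2^{\deg v}$ over the branching variables $v$;
\item $S$, the number of stubs of links and branching variables.
\end{itemize}
All three are nondecreasing in the set. Give each stub an independent uniform \emph{mark} in $(0,1)$. Write $N(\theta),X(\theta),S(\theta)$ for the values attached to the stubs with marks below $\theta$.

\begin{lemma}[Stubs Below a Line]\label{lem:marks}
Let $K\ge1$. With probability at least $1-CK^{-3}-o(1)$, all $\theta\in[Kn^{-1/3},1]$ satisfy
\begin{equation}\label{eq:marks}
N(\theta)\ge cn\theta^3,\qquad X(\theta)\le Cn\theta^3,\qquad S(\theta)\le Cn\theta^2 .
\end{equation}
Moreover, w.h.p.\ the following hold: $X(\theta)\le CN(\theta)$ for all $\theta$; no variable has four stubs below $n^{-0.3}$; $N(n^{-0.35})=0$; and $S(n^{-0.35})\ge cn^{0.3}$.
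\end{lemma}

\begin{proof}
W.h.p.\ $2m$ lies between Poisson variables of means $n/2$ and $8n$. By monotonicity we may therefore take a Poisson number of stubs with one of these means. The variables then receive their stubs independently. So $N(\theta)$, $X(\theta)$ and $S(\theta)$ are sums of $n$ i.i.d.\ terms. The first and second moments of a term are both of order $\theta^3$ for $N$ and $X$, and both of order $\theta^2$ for $S$.

By Chebyshev's inequality, \eqref{eq:marks} fails at a given $\theta$ with probability $O(1/(n\theta^3))$. Sum this over the powers of $2$ in $[Kn^{-1/3}/2,1]$ and use monotonicity in $\theta$. This proves the first claim. Chebyshev's inequality also gives the bound on $S(n^{-0.35})$.

The expected number of variables with four stubs below $n^{-0.3}$ is $O(n^{-0.2})$. The expected number with three stubs below $n^{-0.35}$ is $O(n^{-0.05})$. Finally, $X(\theta)\le CN(\theta)$ follows from \eqref{eq:marks} with $K=n^{1/30}$ when $\theta\ge n^{-0.3}$. For smaller $\theta$ we have $X(\theta)=8N(\theta)$.
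\end{proof}

\begin{proposition}[Structure of the Core]\label{prop:core}
Let $N,X,S$ be the values attached to the stubs of the core.
\begin{enumerate}
\item[(a)] Given the clauses outside the core and the stubs of the core, the core is uniformly paired.
\item[(b)] W.h.p.\ $X\le CN$.
\item[(c)] For fixed $k$, $\ \prob[N\ge k\text{ and }S>Cn^{1/3}N^{2/3}]\le C/k+o(1)$.
\item[(d)] W.h.p., if $1\le N\le\log n$, then all branching variables have degree $3$ and $S\ge cn^{0.3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the stubs of the core are paired in another way, the same deletions remain possible and stop at the same set of stubs. This proves (a).

For the other parts, we reveal the pairing while we delete. At each step take a stub of a pure variable, reveal its partner, and delete both. First decide whether the partner belongs to a pure variable. If it does not, it is uniform among the remaining stubs of links and branching variables, and we take it to be the one with the largest mark. This gives the correct law because, given the earlier deletions, the relative order of the marks of these stubs is uniform.

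Let $\theta$ be the last mark so taken, with $\theta=1$ at the start. By induction, the variables that still have both signs are those with both signs below $\theta$, and their remaining stubs are those below $\theta$. So at the end
\[
(N,X,S)=(N(\theta),X(\theta),S(\theta))
\]
for some random $\theta$. Part (b) now follows from Lemma~\ref{lem:marks}.

For (c), apply \eqref{eq:marks} with $K=ck^{1/3}$ and $c$ small. Then $N\ge k$ forces $\theta\ge Kn^{-1/3}$, and hence $S\le Cn\theta^2\le Cn^{1/3}N^{2/3}$. For (d), note that w.h.p.\ $1\le N\le\log n$ forces $n^{-0.35}<\theta<n^{-0.3}$.
\end{proof}

\paragraph{Large kernels.}
Next we show that a large random kernel is almost never satisfiable. We allow a few pure stubs, because Section~\ref{sec:lower} needs them.

\begin{lemma}[Large Kernels Are Unsatisfiable]\label{lem:unsat}
Fix $A$. Consider a uniformly paired formula with $N$ branching variables and $X\le AN$, in which $a$ stubs belong to pure variables. It is satisfiable with probability at most $C_A\,a/N+\varepsilon_A(N)$, where $\varepsilon_A(N)\to0$ as $N\to\infty$.
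\end{lemma}

\begin{proof}
After contraction we may assume that there are no links. We may also assume that $N$ is large and $a\le N$. The number $M$ of stubs then lies between $3N$ and $(A+1)N$. Branching variables have degree at most $\Delta=\log_2(AN)$.

Fix a branching variable and assign it a value. We propagate this choice, keeping the set $U$ of stubs that are forced to be false and whose partners are not yet revealed. Initially $|U|\ge1$. At each step, remove a stub from $U$ and reveal its partner $e$. There are three cases.
\begin{itemize}
\item If $e\in U$, we have a contradiction and stop.
\item If $e$ belongs to an unassigned branching variable, make $e$ true and add the stubs of the opposite literal to $U$. Then $|U|$ does not decrease, and it increases if $e$ is fertile.
\item Otherwise $|U|$ decreases by one.
\end{itemize}
Let $T=\lfloor N^{0.6}\rfloor$. In each of the first $T$ steps, $|U|$ increases with probability at least $u=1/(2A+2)$. It decreases with probability at most $u'=(a+2\Delta T)/N$. If $u'\ge u/2$, the claimed bound is trivial, so suppose that $u'<u/2$.

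Until the process stops, $|U|$ dominates a walk started at $1$ that steps up with probability $u$, steps down with probability $u'$, and otherwise stays put. This walk hits $0$ with probability $u'/u$. With probability $1-o(1)$ it exceeds $uT/8$ at all times between $T/2$ and $T$. A step with $|U|>uT/8$ gives a contradiction with probability at least $(uT/8-1)/M$, and $T^2/M\to\infty$.

So the chosen value extends to a satisfying assignment with probability at most $u'/u+o(1)$. Sum over the two values.
\end{proof}

\subsection{Pruning Algorithm}

\paragraph{Rounds.}
Let $F$ be a formula, and fix an order on the stubs of each literal. For a simple input formula we order them by the literal of the partner. Define $F=G_0\supseteq G_1\supseteq\cdots$ as follows. A stub of $G_j$ is \emph{exposed} if its variable is pure in $G_j$ and it is the first stub of its literal in $G_j$. To obtain $G_{j+1}$, delete every chain of $G_j$ that has an exposed end.

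Such a chain can be deleted one clause at a time by the pure variable rule. So every $G_j$ contains the core. We expose only one stub of each variable so that the algorithm never has to remember a position in a list.

\begin{proposition}[Constant Memory per Round]\label{prop:space}
Given any simple formula $F$ and any $J$, the clauses of $G_J^*$ can be listed deterministically in space $O(J+\log n)$.
\end{proposition}

\begin{proof}
Define sets of stubs $P_j$. Let $P_0$ contain all stubs. At a variable where $P_j$ has type $(1,1)$, let $P_{j+1}$ agree with $P_j$. At every other variable, let $P_{j+1}$ consist of the stubs of $G_{j+1}$. The two stubs of a link are always deleted together. So by induction, at each variable either $P_j$ agrees with $G_j$, or $P_j$ has type $(1,1)$ and $G_j$ has no stub.

The machine keeps a stack and one pointer to a stub. The pointer can move to the partner, to the next or previous stub of the same literal, or to the first stub of the opposite literal. It can also detect that such a move is impossible. Each move uses $O(\log n)$ scratch space, which is then released.

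We construct a procedure $\mathrm{Test}_j$ that decides whether the stub under the pointer lies in $P_j$ and returns the pointer to that stub. The procedure $\mathrm{Test}_0$ is trivial. Suppose that $\mathrm{Test}_j$ is available and the pointer is at $e\in P_j$. Each of the following tasks needs only $O(1)$ further bits.
\begin{enumerate}
\item \emph{Decide whether the literal of $e$ has an earlier stub in $P_j$.} Scan backwards until a member of $P_j$ is found or the list ends. Then scan forwards to the next member of $P_j$, or to the first member if none was found. This member is $e$. Later stubs are handled in the same way.
\item \emph{If there is no earlier stub, count the stubs of the opposite literal in $P_j$, up to two.} Scan that literal. Then return to $e$, which is the first member of $P_j$ in its own list.
\item \emph{Decide whether the variable of $e$ has type $(1,1)$ in $P_j$, and whether $e$ is exposed.} Tasks 1 and 2 determine both.
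\item \emph{If $e$ is terminal in $G_j$, move to the other end of its chain.} Follow the definition of a chain, using Task 3 to recognize links. Every variable met has a stub in $G_j$, so $P_j$ agrees with $G_j$ there.
\end{enumerate}
Task 4 does not record the length of the chain. Performing it twice returns the pointer to $e$.

The procedure $\mathrm{Test}_{j+1}$ works as follows. If $e\notin P_j$, it answers no. If $e\in P_j$ and its variable has type $(1,1)$, it answers yes. Otherwise $e$ is terminal in $G_j$. The procedure then goes to the other end of the chain, notes whether that end is exposed, and comes back. It answers yes if neither end is exposed.

Each level of the recursion keeps $O(1)$ bits on the stack, so $\mathrm{Test}_J$ runs in space $O(J+\log n)$. To list $G_J^*$, run through all stubs with a second pointer. For each stub in $P_J$ whose variable is not of type $(1,1)$, perform Task 4 and print the two end literals.
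\end{proof}

\paragraph{Number of rounds.}
We now show that a random formula is pruned quickly. The reason is that deleting a chain creates, on average, fewer than one new pure stub. This remains true at the threshold.

\begin{proposition}[Logarithmically Many Rounds]\label{prop:rounds}
W.h.p., for every choice of the orders, $G_J$ is the core when $J=\lceil C\log n\rceil$.
\end{proposition}

\begin{proof}
The orders may depend on the pairing. We therefore compare with a slower process $F=H_0\supseteq H_1\supseteq\cdots$ that does not use them. A variable that is first pure in $H_i$, where it has $k$ stubs, \emph{fires} in the step from $H_{i+k-1}$ to $H_{i+k}$. The step from $H_j$ to $H_{j+1}$ deletes all chains of $H_j$ that end at a firing variable.

\emph{Comparison.} We show by induction that $G_j\subseteq H_j$. Suppose that $v$ fires in the step from $j$ to $j+1$, so that $j=i+k-1$ with $i,k$ as above. In $G_i$ the variable $v$ has at most $k$ stubs, all of one sign. It loses a stub in each round while it has any, so it has at most one in $G_j$.

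Take a chain of $H_j$ that ends at $v$, and a maximal run of consecutive clauses of this chain that lie in $G_j$. The end stub of the run on the side of $v$ is the only stub of its variable in $G_j$, so it is exposed. The inner variables of the run are links of $G_j$. Hence the run is absent from $G_{j+1}$, as required.

It now suffices to show that w.h.p.\ $H_J$ has no pure variable.

\emph{Degrees.} Given the clauses deleted before time $j$, the formula $H_j$ is uniformly paired. Let it have $M$ stubs of branching variables and $b$ stubs of variables that are about to fire. Call a stub of a branching variable \emph{hit} if its chain ends at a firing variable. The number $h$ of hit stubs is at most $b$. Given $h$, they form a uniform subset of the $M$ stubs.

As in Proposition~\ref{prop:core}, we may couple the process with the marks so that the hit stubs are always those with the $h$ largest marks. The branching variables of $H_j$, and their stubs, are then those below some line $\theta_j$. By Lemma~\ref{lem:marks}, w.h.p.\ the values attached to $H_j$ satisfy
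\begin{equation}\label{eq:reg}
X_j\le CN_j
\end{equation}
for all $j$. We make no further use of the marks.

\emph{Potential.} For $1<r\le3/2$ we have $d(r^d-1)\le (r-1)d^2r^d\le C(r-1)2^d$. So we can fix an absolute constant $r>1$ such that \eqref{eq:reg} implies
\begin{equation}\label{eq:r}
\sum_{v\text{ branching}} r^{\deg v}\Big(\deg v-\frac12\Big)\le M+C(r-1)X_j-\frac{N_j}{2}\le M .
\end{equation}
Give each stub of a pure variable of $H_j$ the weight $r^t$, where the variable fires in the step that ends at time $j+t$. Let $\Phi_j$ be the total weight.

The stubs that are pure in $H_j$ contribute at most $\Phi_j/r-b$ to $\Phi_{j+1}$. A link loses both of its stubs or neither. A stub of a branching variable becomes pure exactly when it is not hit and all stubs of the opposite literal are hit. Given $h$, this has probability at most $h/M$. For a fertile stub it has probability at most
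\[
\frac{h(h-1)(M-h)}{M(M-1)(M-2)}\le\frac hM\cdot\frac{M-1}{4(M-2)}\le\frac{h}{2M},
\]
since $M\ge3$. A new pure stub of $v$ has weight at most $r^{\deg v}$, and every branching variable has a fertile stub. By \eqref{eq:r}, the expected weight of the new pure stubs is therefore at most $h\le b$.

Thus $\E[\Phi_{j+1}\mid\text{past}]\le\Phi_j/r$ whenever \eqref{eq:reg} holds at time $j$. The initial degrees are binomial with mean at most $4$, so $\E\Phi_0=O(n)$. A nonzero potential is at least $1$. Hence
\[
\prob[\Phi_J>0]\le O(n)\,r^{-J}+o(1)=o(1)
\]
for $J=\lceil C\log n\rceil$ with $C$ large.
\end{proof}

\paragraph{Algorithm.}
The algorithm is shown in Figure~\ref{fig:alg}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.88\textwidth}
\textit{Input:} A formula with $n$ variables and $m$ clauses.
\begin{enumerate}
\item If $m<n/2$, answer ``satisfiable''. If $m>2n$, answer ``unsatisfiable''.
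\item Let $J$ be as in Proposition~\ref{prop:rounds}. Count the variables that occur in $G_J^*$.
\item If there are more than $\log n$, answer ``unsatisfiable''.
\item Otherwise decide whether $G_J^*$ is satisfiable by trying all assignments, and give that answer.
\end{enumerate}
\end{minipage}}
\caption{Deciding a random formula.}\label{fig:alg}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The formula $G_J^*$ is never stored. Its clauses are recomputed by Proposition~\ref{prop:space} whenever they are needed, so the algorithm uses space $O(\log n)$.

Step 1 is correct w.h.p., and Step 4 is always correct. By Proposition~\ref{prop:rounds}, w.h.p.\ $G_J^*$ is the kernel. In that case Step 3 errs only if the kernel has more than $\log n$ variables and is satisfiable. This has probability $o(1)$ by Proposition~\ref{prop:core}(a,b) and Lemma~\ref{lem:unsat} with $a=0$.
\end{proof}

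\section{Lower Bound in the Window}\label{sec:lower}

We deduce Theorem~\ref{thm:lower} from a statement about distributions. Fix $\Lambda$, and assume throughout that $|m-n|\le\Lambda n^{2/3}$ and that $n$ is large.

\begin{theorem}[Planting a Branching Program]\label{thm:plant}
There is $D=D(\Lambda)$ with the following property. For every branching program $B$ of size at most $n^{1/13}$ there is a random projection $\pi$ such that, for every input $w$:
\begin{enumerate}
\item[(i)] $\pi(w)$ is a simple formula with $m$ clauses, and it is satisfiable if and only if $B$ accepts $w$;
\item[(ii)] $\prob[\pi(w)=G]\le D\cdot\prob[\F(n,m)=G]$ for every formula $G$.
\end{enumerate}
\end{theorem}

The construction uses two kernels on two variables of degree $3$. Writing $x,y$ for the literals that occur twice, they are
\[
K_0=(x\vee x)\wedge(y\vee y)\wedge(\neg x\vee\neg y),\qquad
K_1=(x\vee y)\wedge(y\vee\neg y)\wedge(\neg x\vee x).
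\]
The formula $K_0$ is unsatisfiable and $K_1$ is satisfiable. One passes from $K_0$ to $K_1$ by shifting the second literals of the three clauses cyclically.

Call a simple formula \emph{$k$-good} if both of the following hold.
\begin{itemize}
\item Its kernel has at most $k$ variables, and consists of one copy of $K_0$ and any number of copies of $K_1$, on disjoint pairs of variables.
\item Every chain of its core has at least $n^{1/4}$ links.
\end{itemize}
We need three lemmas.

\begin{lemma}[The Kernel Is Bounded]\label{lem:tight}
For every $\varepsilon>0$ there is $k=k(\Lambda,\varepsilon)$ such that, for all large $n$, the kernel of $\F(n,m)$ has fewer than $k$ variables with probability at least $1-\varepsilon$.
\end{lemma}

\begin{lemma}[Good Formulas Are Common]\label{lem:good}
There are $k$ and $\gamma>0$, depending only on $\Lambda$, such that $\F(n,m)$ is $k$-good with probability at least $\gamma$.
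\end{lemma}

\begin{lemma}[Permutation Programs]\label{lem:perm}
Let $B$ be a branching program of size $s$. There are $W=O(s)$, $\ell=O(s^2)$ and permutations $\sigma_1,\dots,\sigma_\ell$ of $\{1,\dots,W\}$, each depending on at most one input bit, with the following property. The product $\sigma_\ell\cdots\sigma_1$ is the cycle $(1\,2\,3)$ if $B$ accepts, and the identity if $B$ rejects.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
We show that a large kernel would stay unsatisfiable after enough clauses are removed to make the formula subcritical.

Fix a large $\Lambda'>\Lambda$. Let $F$ come from the pairing model. Obtain $F'$ by removing uniformly chosen clauses until $\lfloor n-\Lambda'n^{2/3}\rfloor$ remain. By \eqref{eq:window},
\begin{equation}\label{eq:thin}
\prob[F\text{ is simple and }F'\text{ is unsatisfiable}]\le C\Lambda'^{-3}.
\end{equation}

Condition on the stubs of the core of $F$. Suppose that they satisfy $N\ge k$, $X\le CN$ and $S\le Cn^{1/3}N^{2/3}$. Each clause is removed with probability at most $C\Lambda'n^{-1/3}$, so the expected number of removed core stubs is at most $C\Lambda'N^{2/3}$. By Markov's inequality, at most $N^{3/4}$ are removed, except with probability $C\Lambda'k^{-1/12}$.

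In that case, for large $k$, what remains of the core has at least $N/2$ branching variables. It has at most $N^{3/4}\log_2(CN)$ pure stubs, and its value of $X$ has not increased. Given its stubs, it is uniformly paired. By Lemma~\ref{lem:unsat}, the probability that it is satisfiable tends to $0$ as $k\to\infty$.

Combining this with \eqref{eq:thin} and Proposition~\ref{prop:core}(b,c) gives
\[
\limsup_{k\to\infty}\ \limsup_{n\to\infty}\ \max_m\ \prob[F\text{ is simple and }N\ge k]\le C\Lambda'^{-3}.
\]
The lemma follows because $\Lambda'$ is arbitrary and $F$ is simple with probability at least $c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
By \eqref{eq:window}, $\F(n,m)$ is unsatisfiable with probability bounded below in terms of $\Lambda$. An unsatisfiable formula has a nonempty kernel. So by Lemma~\ref{lem:tight} and Proposition~\ref{prop:core}(d), there is $k$ such that the following event has probability bounded below: $1\le N\le k$, all branching variables of the core have degree $3$, and $S\ge cn^{0.3}$. On this event $N$ is even, because the kernel has $3N$ stubs.

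Condition on such a set of core stubs and on the clauses outside the core. The core is then a uniform pairing conditioned to be simple. It suffices to show that the unconditioned pairing is simple and of the required form with probability bounded below.

Let $\mathcal E$ be the event that every chain has at least $n^{1/4}$ links and no cycle of links has length $1$ or $2$. On $\mathcal E$ the core is simple. Following each chain step by step shows that some chain is too short with probability $O(k^2n^{1/4}/S)=o(1)$. There are $S/2-O(k)$ links, so the expected numbers of link cycles of lengths $1$ and $2$ tend to $1/2$ and $1/4$. Hence $\prob[\mathcal E]\ge1/4-o(1)$.

The event $\mathcal E$ is invariant under permutations of the $3N$ terminal stubs. So given $\mathcal E$, the kernel is uniformly paired. It has the required form with probability at least $1/(3k)!$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:perm}]
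Let $u$ be the start node and $v\ne u$ the accepting sink. An input selects one outgoing edge at every node other than the sinks. The selected edges form two trees, one for each sink.

Let $\phi$ be the product, in a fixed order of the nodes, of the transpositions along the selected edges. Each factor depends on one input bit. Each factor merges two cycles of the product of the earlier factors, so the cycles of $\phi$ are the node sets of the two trees. Thus $B$ accepts if and only if $u$ and $v$ lie on the same cycle of $\phi$.

Add new points $v_1,\dots,v_s,p,q$, which $\phi$ fixes. Multiplying from right to left, put
\[
\psi=\big((v\ v_1\ \cdots\ v_s)\,\phi\big)^s,\qquad \alpha=\psi^{-1}\,(v_1\ \cdots\ v_s)\,\psi .
\]
If $B$ rejects, the orbit of $u$ under $\phi$ avoids $v$, so $\psi(u)$ is a node of $B$. If $B$ accepts and $j\le s$ is least with $\phi^j(u)=v$, then $\psi(u)=v_{s-j+1}$. Hence $\alpha$ fixes $u$ if and only if $B$ rejects. It always fixes $p$ and $q$.

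Next put
\[
\beta=(u\ p)\,\alpha\,(u\ p)\,\alpha^{-1}=(u\ p)(\alpha(u)\ p).
\]
If $B$ rejects, then $\beta$ is the identity. If $B$ accepts, then $\beta(u)=p$ and $\beta(q)=q$. So $(u\ q)\,\beta\,(u\ q)\,\beta^{-1}$ is the identity if $B$ rejects, and the fixed $3$-cycle $(u\ q)(p\ q)$ if $B$ accepts. It is a product of $O(s^2)$ permutations of $2s+2$ points, each depending on at most one bit. It remains to rename the points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plant}]
Take $k,\gamma$ from Lemma~\ref{lem:good} and $W,\ell,\sigma_t$ from Lemma~\ref{lem:perm}. Then $W(\ell+1)=O(n^{3/13})\le n^{1/4}$. Draw $F$ from $\F(n,m)$ conditioned to be $k$-good. This is the only randomness in $\pi$, and it does not depend on $w$.

\emph{Construction.} Write the copy of $K_0$ in the kernel as $\bigwedge_{i=1}^3(a_i\vee b_i)$, with clauses and literals in the order displayed above. Its $i$-th clause comes from a chain $\neg a_i\to\dots\to b_i$ of the core. For $i=1,2,3$, let $z_{i,0},\dots,z_{i,\ell}$ be the first $\ell+1$ inner literals of chain $i$. For $i=4,\dots,W$, let $z_{i,0},\dots,z_{i,\ell}$ be the successive further blocks of $\ell+1$ literals on chain $1$.

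To obtain $\pi(w)$ from $F$, make the replacement
\[
(z_{i,t-1}\to z_{i,t})\quad\longmapsto\quad(z_{i,t-1}\to z_{\sigma_t(i),t})
\qquad(1\le i\le W,\ 1\le t\le\ell).
\]
The literals $z_{i,t}$ belong to distinct links, and every clause outside the core contains a variable outside the core. So $\pi(w)$ is simple and has $m$ clauses. The presence of any given clause depends on at most one bit of $w$, so $\pi$ is a projection.

\emph{Proof of (i).} We have only changed the pairing of the stubs of the core. The core of $\pi(w)$ is therefore the rewired core of $F$. A chain that enters at $z_{i,0}$ now leaves at $z_{\sigma_\ell\cdots\sigma_1(i),\ell}$.

If $B$ rejects $w$, the kernel is unchanged. It contains $K_0$ and is unsatisfiable. If $B$ accepts $w$, the chain from $\neg a_i$ ends at $b_{i+1}$, with indices modulo $3$. This turns $K_0$ into $K_1$. The kernel is then a disjoint union of copies of $K_1$ and is satisfiable.

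\emph{Proof of (ii).} Fix $w$. Suppose that we are given $\pi(w)$ and the three terminal stubs at which the three chains start. There are at most $(3k)^3$ choices for these stubs. We know the permutations $\sigma_t$, so walking along the three chains identifies every $z_{i,t}$. We can then undo the replacement and recover $F$.

So the map $F\mapsto\pi(w)$ is at most $(3k)^3$-to-one. All simple formulas with $m$ clauses are equally likely under $\F(n,m)$. Hence (ii) holds with $D=(3k)^3/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\delta=1/(10D)$. By Theorem~\ref{thm:plant}, for every input $w$,
\begin{equation}\label{eq:err}
\prob[f(\pi(w))\ne B(w)]\le1/10 .
\end{equation}
A majority of $O(s)$ independent copies errs with probability less than $2^{-s}$. The program reads at most $s$ input bits, so some fixed choice of the copies is correct on all inputs. This proves (i).

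For (ii) we use two results of Razborov and Smolensky~\cite{Ra,Sm87,Sm93}. First, a depth-$d$ circuit of size $Z$ with the given gates is computed by a random polynomial over $\mathbb F_p$ of degree at most $(C_p\log Z)^d$, with error at most $1/10$ at each input. Second, a random polynomial that computes the majority of $\nu$ bits with error at most $1/5$ at each input has degree $\Omega(\sqrt\nu)$.

Let $B$ compute the majority of $\nu=\lfloor n^{1/27}\rfloor$ bits. It can be taken of size $O(\nu^2)\le n^{1/13}$. Composition with a projection does not increase the degree of a polynomial. So \eqref{eq:err} gives $(C_p\log Z)^d=\Omega(n^{1/54})$, which is (ii).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} E.~Allender and K.-J.~Lange. $\mathrm{RUSPACE}(\log n)\subseteq\mathrm{DSPACE}(\log^2n/\log\log n)$. \emph{Theory Comput. Syst.} 31, 1998.
\bibitem{APT} B.~Aspvall, M.~Plass and R.~Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. \emph{Inform. Process. Lett.} 8, 1979.
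\bibitem{Ba} D.~Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$. \emph{J. Comput. System Sci.} 38, 1989.
\bibitem{BT} A.~Bogdanov and L.~Trevisan. On worst-case to average-case reductions for NP problems. \emph{SIAM J. Comput.} 36, 2006.
\bibitem{BBCKW} B.~Bollob\'as, C.~Borgs, J.~Chayes, J.~H.~Kim and D.~Wilson. The scaling window of the 2-SAT transition. \emph{Random Structures Algorithms} 18, 2001.
\bibitem{CKT} P.~Cheeseman, B.~Kanefsky and W.~Taylor. Where the really hard problems are. \emph{IJCAI}, 1991.
\bibitem{CR} V.~Chv\'atal and B.~Reed. Mick gets some (the odds are on his side). \emph{FOCS}, 1992.
\bibitem{CM} S.~Cook and P.~McKenzie. Problems complete for deterministic logarithmic space. \emph{J. Algorithms} 8, 1987.
\bibitem{CFS} C.~Cooper, A.~Frieze and G.~Sorkin. Random 2-SAT with prescribed literal degrees. \emph{Algorithmica} 48, 2007.
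\bibitem{GMZ} D.~Gamarnik, E.~Mossel and I.~Zadik. Sharp thresholds imply circuit lower bounds: from random 2-SAT to planted clique. arXiv:2311.04204, 2023.
\bibitem{Go} A.~Goerdt. A threshold for unsatisfiability. \emph{J. Comput. System Sci.} 53, 1996.
\bibitem{JLL} N.~Jones, Y.~E.~Lien and W.~Laaser. New problems complete for nondeterministic log space. \emph{Math. Systems Theory} 10, 1976.
\bibitem{Ki} J.~H.~Kim. Finding cores of random 2-SAT formulae via Poisson cloning. arXiv:0808.1599, 2008.
\bibitem{MR} G.~Miller and J.~Reif. Parallel tree contraction and its application. \emph{FOCS}, 1985.
\bibitem{MSL} D.~Mitchell, B.~Selman and H.~Levesque. Hard and easy distributions of SAT problems. \emph{AAAI}, 1992.
\bibitem{Ra} A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Math. Notes} 41, 1987.
\bibitem{Re} O.~Reingold. Undirected connectivity in log-space. \emph{J. ACM} 55, 2008.
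\bibitem{Sa} W.~Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{J. Comput. System Sci.} 4, 1970.
\bibitem{Sm87} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. \emph{STOC}, 1987.
\bibitem{Sm93} R.~Smolensky. On representations by low-degree polynomials. \emph{FOCS}, 1993.
\end{thebibliography}

\end{document}
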